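\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sI}{\mathcal I}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\diag}{diag}

\title{Surfaces with $K^2=3$ and $K^2=4$ whose bicanonical system has base points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
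We construct minimal complex surfaces of general type with $p_g=0$ and $K^2=3$ whose bicanonical system has exactly two base points, and surfaces with $p_g=0$ and $K^2=4$ whose bicanonical system has exactly one base point. Hence Reider's bound $K^2\ge 5$ for the freeness of $|2K|$ is sharp. This disproves both cases of a conjecture of Weng and answers two questions of Favale and Pignatelli.
\end{abstract}

\tableofcontents

\section*{Introduction}

In \cite{Reider} Reider proved that the bicanonical system $|2K_X|$ of a minimal surface $X$ of general type is free of base points if $K_X^2\ge 5$. The same is true if $p_g(X)>0$, by work of Bombieri, Francia, Reider, Catanese and Ciliberto (see \cite[Section 3]{MP02}). Thus base points can only occur for $p_g=0$ and $K^2\le 4$. For $K^2=1$ the system is a pencil of positive self-intersection, so they do occur. For $K^2=2$ examples were found by Mendes Lopes and Pardini \cite{MP08}.

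For the remaining values $K^2=3$ and $K^2=4$, Weng conjectured that there are no base points \cite{Weng}; see also \cite[Question 1]{MP02}. For $K^2=4$, Langer \cite{Langer} extended a result of Weng and showed that there is no fixed component. Catanese and Tovena \cite{CT} and Kotschick \cite{Kot} related this case to the fundamental group, and their results imply freeness when $H^2(\pi_1(X),\ZZ/2\ZZ)=0$. The closest earlier work is that of Favale and Pignatelli \cite{FP}. They found surfaces with $K^2=3$ on which a twisted system $|2K_X+\eta|$, with $\eta\neq0$ torsion, has two base points, although $|2K_X|$ itself is free. They ask whether $|2K_X|$ can have base points for $K^2=3$ or $4$, and whether the number of base points can be odd \cite[Questions 1 and 2]{FP}.

In this paper we answer these questions affirmatively. We construct two families of smooth surfaces with ample canonical class and $p_g=q=0$.
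\begin{description}
\item[$K^2=3$.] The system $|2K_X|$ has exactly two base points, both simple (Theorem \ref{thm3}). The family has four moduli and $\pi_1(X)=\ZZ/4\ZZ\times\ZZ/2\ZZ$.
\item[$K^2=4$.] The system $|2K_X|$ has exactly one base point, which is simple. The bicanonical map is birational onto a surface of degree $15$ in $\PP^4$ (Theorem \ref{thm4}). Every deformation of $X$ has a bicanonical base point as well (Theorem \ref{thmdef}).
\end{description}

The first surfaces are free quotients of bidouble covers of the del Pezzo surface of degree $6$. The second are quotients $Y/G$ by a free action of $G=(\ZZ/2\ZZ)^2$, where $K_Y=2L$ and $L$ moves in a pencil whose four base points form one orbit. We obtain $Y$ in two steps.
\begin{description}
\item[Step 1] We build a pencil of plane quartics $\det M=0$, where $M$ is a symmetric $4\times4$ matrix. Modulo one variable $z$ the matrix is diagonal. The remaining entries are chosen so that the rank drops to $2$ along a conic in each of the six fibers with nontrivial stabilizer.
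\item[Step 2] We normalize and take the double cover given by the product of $z$ and the adjugate of $M$, divided by the equation of these six fibers.
\end{description}
In both cases we write down a basis of $H^0(2K_X)$ and read off the base locus. All computations can be checked by hand.

\section{Preliminaries}

We work over $\CC$ and write $i=\sqrt{-1}$. Our conventions are the following.
\begin{itemize}
\item A base point is \emph{simple} if it is a reduced isolated point of the base scheme;
\item $M^*$ is the adjugate of a square matrix $M$;
\item rows and columns of $4\times4$ matrices are numbered $0,1,2,3$.
\end{itemize}
A minimal surface $X$ of general type satisfies $\chi(\sO_X)\ge1$ and $H^1(2K_X)=0$ \cite[Chapter VII]{BHPV}. Hence
\begin{equation}\label{P2}
p_g(X)=0\quad\Longrightarrow\quad q(X)=0\ \text{ and }\ h^0(2K_X)=K_X^2+1 .
\end{equation}

We need two classical facts on symmetric determinants (compare \cite{Cat81} and \cite{Bea}). Recall that the symmetric $4\times4$ matrices of rank $3,2,1,0$ form smooth strata of codimension $1,3,6,10$. Under the trace pairing, the conormal space of the stratum through $M$ consists of the symmetric matrices $N$ with $MN=0$.

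\begin{lemma}\label{lemnodes}
Let $M$ be a symmetric $4\times 4$ matrix of holomorphic functions on a smooth threefold, transversal to all rank strata, and let $S=\{\det M=0\}$. Then $M$ has rank at least $2$ everywhere. The surface $S$ is smooth where the rank is $3$ and has ordinary nodes where the rank is $2$. The equations $w_jw_k=M^*_{jk}$ define a reduced double cover of $S$ which is smooth and is branched exactly at the nodes.
\end{lemma}

\begin{proof}
The first claim holds for dimension reasons. At a point of rank $3$ the surface is smooth and $M^*|_S$ has rank one, so the cover is \'etale. Near a point of rank $2$, the matrix $M$ is congruent to the direct sum of the $2\times 2$ unit matrix and $\left(\begin{smallmatrix}\alpha&\beta\\ \beta&\gamma\end{smallmatrix}\right)$. By transversality $\alpha,\beta,\gamma$ are local coordinates. Then $S=\{\alpha\gamma=\beta^2\}$, and after a linear change of the $w_j$ the cover is the plane $w_0=w_1=0$, $(w_2^2,w_2w_3,w_3^2)=(\gamma,-\beta,\alpha)$.
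\end{proof}

\begin{lemma}\label{lemquartic}
Let $C=\{\det M=0\}\subset\PP^2$ be a smooth quartic, where $M$ is a symmetric $4\times 4$ matrix of linear forms. Let $z=0$ be a line transversal to $C$, and let $\pi\colon\tilde C\to C$ be the smooth double cover defined by $w_jw_k=zM^*_{jk}$. Then $H^0(\pi^*\sO_C(1))=\pi^*H^0(\sO_C(1))$.
\end{lemma}

\begin{proof}
Since $C$ is smooth, $M$ has rank $3$ along $C$. So the cokernel in
\[
0\to\sO_{\PP^2}(-1)^4\xrightarrow{\,M\,}\sO_{\PP^2}^4\to\sM\to0
\]
is a line bundle on $C$, and the bilinear form $M^*$ induces an isomorphism $\sM^2\cong\sO_C(3)$. It follows that $\pi_*\sO_{\tilde C}=\sO_C\oplus\sN^{-1}$ with $\sN=\sM^{-1}(2)$. The anti-invariant part of $H^0(\pi^*\sO_C(1))$ is therefore $H^0(\sM(-1))$, which vanishes by the exact sequence.
\end{proof}

\section{Surfaces with $K^2=3$}

\subsection{The covering surface}

Let $P\subset(\PP^1)^3$ be the del Pezzo surface of degree $6$ with affine equation $xy=t$. The complement of the torus is a hexagon $B\in|-K_P|$. Its sides are the two curves
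\[
\Lambda_0=\{x=0,\ y=\infty\},\qquad \Lambda_\infty=\{x=\infty,\ y=0\}
\]
and the four components of the fibers $t=0$ and $t=\infty$. Let $H_x,H_y,H_t$ be the polar divisors of $x,y,t$. They have square $0$, any two of them have intersection number $1$, and their sum is anticanonical. The map $(x,t)\colon P\to\PP^1\times\PP^1$ is the blow-up of $(0,0)$ and $(\infty,\infty)$.

\begin{notation}
For $c=(c_0:\ldots:c_4)\in\PP^4$ put
\[
\gamma(x,t)=c_0(x^4t^2+1)+c_1(x^4+t^2)+c_2t(x^4+1)+c_3x^2(t^2+1)+c_4x^2t .
\]
Let $\Gamma_1\in|4H_x+2H_t|$ and $\Gamma_2\in|4H_y+2H_t|$ be the curves defined by $\gamma(x,t)$ and $\gamma(y,-t)$. Let $\pi\colon Y\to P$ be the bidouble cover
\[
u^2=\gamma(x,t),\qquad v^2=\gamma(y,-t),
\]
where $u$ and $v$ are fiber coordinates on $\sO(2H_x+H_t)$ and $\sO(2H_y+H_t)$.
\end{notation}

Since $\gamma(-x,t)=\gamma(x,t)=x^4t^2\gamma(1/x,1/t)$, the formulas
\begin{align*}
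g(x,y,t,u,v)&=(y,\,-x,\,-t,\,v,\,-u),\\
h(x,y,t,u,v)&=\Big(\frac1x,\ \frac1y,\ \frac1t,\ \frac{u}{x^2t},\ -\frac{v}{y^2t}\Big)
\end{align*}
define automorphisms of $Y$. They commute and generate a group $G\cong\ZZ/4\ZZ\times\ZZ/2\ZZ$.

\begin{lemma}\label{lemopen}
The following conditions hold on a nonempty open subset of $\PP^4$.
\begin{enumerate}
\item[(i)] $\Gamma_1$ and $\Gamma_2$ are smooth and irreducible and meet transversally.
\item[(ii)] $\Gamma_1\cap\Gamma_2$ is disjoint from $\Lambda_0\cup\Lambda_\infty$.
\item[(iii)] $\Gamma_1\cup\Gamma_2$ avoids the points $(0,0,0)$, $(\infty,\infty,\infty)$ and the eight points with $x^2=y^2=\pm1$.
\end{enumerate}
Under these conditions $Y$ is smooth and $G$ acts freely on $Y$.
\end{lemma}

\begin{proof}
The conditions are open, and we check them for $\gamma=(2t^2+1)x^4+t^2+2$. Put $\rho=(t^2+2)/(2t^2+1)$. The two curves are $x^4=-\rho$ and $y^4=-\rho$. They are smooth and irreducible, and (ii) and (iii) are immediate. We have $t^4=\rho^2$ at the eight distinct roots of $(t^4-1)(t^4+t^2+1)$. Each of them carries four common points of the two curves. As $\Gamma_1\Gamma_2=32$, the intersection is transversal.

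By (i) the surface $Y$ is smooth. For freeness it is enough to consider the involutions $g^2$, $h$ and $g^2h$.

The fixed locus of $g^2$ on $P$ consists of $\Lambda_0$, $\Lambda_\infty$, $(0,0,0)$ and $(\infty,\infty,\infty)$. The line bundles containing $u$ and $v$ are trivialized locally by monomials in $x^2,y^2,t$, and these are $g^2$-invariant. So over the fixed locus $g^2$ acts by $(u,v)\mapsto(-u,-v)$. There is no fixed point by (ii) and (iii).

The fixed points of $h$ on $P$ are given by $x^2=y^2=1$, and those of $g^2h$ by $x^2=y^2=-1$. There $t=\pm1$, and in both cases the action on the fiber is $(u,v)\mapsto(tu,-tv)$. One of the two coordinates changes sign, and both are nonzero by (iii).
\end{proof}

\subsection{The bicanonical system}

\begin{theorem}\label{thm3}
Let $c$ be as in Lemma \ref{lemopen}. Then $X=Y/G$ is a smooth surface with ample canonical class, $p_g=q=0$ and $K_X^2=3$. The base scheme of $|2K_X|$ consists of two simple points.
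\end{theorem}

\begin{proof}
By the formulas for bidouble covers \cite{Cat84} we have $K_Y=\pi^*(-K_P)$ and
\[
H^0(K_Y)=H^0(-K_P)\oplus H^0(H_x-H_y)\oplus H^0(H_y-H_x)\oplus H^0(K_P)=H^0(-K_P).
\]
So $K_Y$ is ample, $K_Y^2=24$ and $K_X^2=3$. The form
\[
\omega=\frac{t^2}{uv}\cdot\frac{dx\wedge dy}{xy}
\]
has divisor $\pi^*B$, and $g^*\omega=\omega$, $h^*\omega=-\omega$. The forms $m\omega$ with $m\in\{1,x^{\pm1},y^{\pm1},t^{\pm1}\}$ are a basis of $H^0(K_Y)$. The $g$-invariant ones are the multiples of $\omega$, and $\omega$ is not $h$-invariant. Hence $p_g(X)=0$, and \eqref{P2} gives $q(X)=0$ and $h^0(2K_X)=4$.

As $\omega^2$ is invariant, $H^0(2K_X)$ is the space of $G$-invariant functions on $Y$ with poles bounded by $2\pi^*B$. It contains
\begin{gather*}
\sigma_0=1,\qquad \sigma_1=t^2+t^{-2},\qquad \sigma_2=x^2+y^2+x^{-2}+y^{-2},\\
\sigma_3=\Big(1+\frac1t\Big)\frac ux+\Big(1-\frac1t\Big)\frac vy .
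\end{gather*}
Indeed, $\sigma_3$ is the sum of the four $G$-translates of $u/x$. The poles of $u/x$ are bounded by the pull-back of $\{x=0\}+H_x+H_t\le 2B$. The four functions are linearly independent, so they form a basis.

We now regard them as sections of $-2K_P$ or of its pull-back. The common zeros of $\sigma_0$ and $\sigma_1$ are $\Lambda_0\cup\Lambda_\infty$, and $g$ exchanges these two curves. Near $\Lambda_0\cap\{t\ne0,\infty\}$ we use coordinates $(x,t)$ on $P$ and put $\bar v=v/y^2$. The four sections become
\[
x^2,\qquad x^2(t^2+t^{-2}),\qquad (1+t^2)(1+x^4t^{-2}),\qquad x\big((1+t^{-1})u+(t-1)\bar v\big).
\]
Since $-2K_P\Lambda_0=2$, the only zeros of $\sigma_2$ on $\Lambda_0$ are $t=\pm i$. All four sections vanish over these two points. There we have
\[
u^2=c_0-c_1+c_2t=-\bar v^2 ,
\]
and this is nonzero by (ii). So $\pi$ is \'etale over both points, and the last factor of the fourth section takes the value $(1-t)(u-\bar v)\ne0$. Hence the base ideal is $(x,1+t^2)$. Altogether we get $16$ reduced points on $Y$, and so two on $X$.
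\end{proof}

\begin{proposition}
These surfaces have fundamental group $\ZZ/4\ZZ\times\ZZ/2\ZZ$ and depend on four moduli.
\end{proposition}

\begin{proof}
By Nori's theorem \cite[Proposition 3.27]{Nori}, on a simply connected surface the complement of a nodal curve whose components are smooth and of positive self-intersection has abelian fundamental group. Thus $\pi_1(P\setminus(\Gamma_1\cup\Gamma_2))$ is abelian and generated by two meridians. Modulo their squares it is the Galois group of $\pi$. So $Y$ is simply connected.

An isomorphism between two of the surfaces $X$ lifts to the universal covers, whose canonical maps are the maps $\pi$. It therefore induces an automorphism of $P$ which normalizes $G$ and matches the branch curves. The identity component of the automorphism group of $P$ is a torus on which $h$ acts by inversion. So the normalizer of $G$ is finite, and the map from our open subset of $\PP^4$ to the moduli space has finite fibers.
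\end{proof}

\section{A pencil of determinantal quartics}

\begin{notation}\label{setup}
Let $T$ be the toric threefold with Cox ring $\CC[t_0,t_1,y_0,y_1,z]$, where
\[
\deg t_j=(1,0),\qquad \deg y_j=(3,1),\qquad \deg z=(0,1),
\]
and $t=(t_0,t_1)\neq0$, $(y_0,y_1,z)\ne0$. It is a $\PP^2$-bundle over the $t$-line, and $\omega_T=\sO(-8,-3)$. We put
\[
s_1=2t_0t_1,\qquad s_2=i(t_0^2+t_1^2),\qquad s_3=t_0^2-t_1^2,\qquad \tau=s_1s_2s_3,
\]
\begin{align*}
e_0&=t_0y_0+t_1y_1, & e_1&=i(t_0y_0-t_1y_1),\\
e_2&=t_0y_1-t_1y_0, & e_3&=-i(t_0y_1+t_1y_0).
\end{align*}
For $a=(a_1,a_2,a_3)\in\CC^3$ let $A_1=a_1zs_1s_2$, $A_2=a_2zs_2s_3$, $A_3=a_3zs_3s_1$ and
\[
M=\begin{pmatrix}
e_0&A_1&A_2&A_3\\ A_1&e_1&A_3&A_2\\ A_2&A_3&e_2&A_1\\ A_3&A_2&A_1&e_3
\end{pmatrix}.
\]
All entries have degree $(4,1)$. We write $f=\det M$ and $S=\{f=0\}\subset T$. The six fibers over $\tau=0$ are called \emph{special}.
\end{notation}

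One checks that $\sum s_j^2=0$, $\sum e_j^2=0$ and
\begin{equation}\label{rel}
e_0s_j+e_ks_l-e_ls_k=0
\end{equation}
for the three cyclic permutations $(j,k,l)$ of $(1,2,3)$. Summing over these permutations, we have
\begin{equation}\label{det}
\begin{aligned}
f={}&e_0e_1e_2e_3-\sum A_j^2(e_0e_j+e_ke_l)+2A_1A_2A_3(e_0+e_1+e_2+e_3)\\
&+\sum\big(A_j^4-2A_k^2A_l^2\big).
\end{aligned}
\end{equation}

We introduce further variables $w=(w_0,\ldots,w_3)$ of degree $(3,2)$, and two linear maps which fix $z$:
\[
\begin{array}{c|c|c|c}
 & t & y & w\\ \hline
g_2&(t_1,-t_0)&(-iy_1,-iy_0)&(w_1,-w_0,-w_3,w_2)\\
g_3&(it_1,it_0)&(iy_0,-iy_1)&(w_2,w_3,-w_0,-w_1)
\end{array}
\]
On $(t,y,w)$ they anticommute and have square $-1$, so they generate a quaternion group $Q_8$. Its center acts as the element $(-1,1)$ of the torus $(\CC^*)^2$ defining the grading. Hence $G=Q_8/\{\pm1\}\cong(\ZZ/2\ZZ)^2$ acts on $T$ and on the total space of $\sO(3,2)^4$. With $g_1=g_2g_3$ we find
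\begin{equation}\label{action}
\begin{array}{c|c|c}
 &(s_1,s_2,s_3)&(e_0,e_1,e_2,e_3)\\ \hline
g_1&(s_1,-s_2,-s_3)&(e_3,e_2,e_1,e_0)\\
g_2&(-s_1,s_2,-s_3)&(e_1,e_0,e_3,e_2)\\
g_3&(-s_1,-s_2,s_3)&(e_2,e_3,e_0,e_1)
\end{array}
\end{equation}
The fixed points of $g_k$ on the $t$-line are the zeros of $s_k$. If $R_k$ is the orthogonal matrix by which $g_k$ acts on $w$, then
\begin{equation}\label{equiv}
M\circ g_k=R_kMR_k^t,\qquad M^*\circ g_k=R_kM^*R_k^t .
\end{equation}
In particular $f$ and $\tau$ are invariant.

\subsection{The nonspecial fibers}

\begin{proposition}\label{proptrans}
For general $a$, the matrix $M$ is transversal to all rank strata on the open subset $\{z\tau\ne0\}$ of $T$.
\end{proposition}

\begin{proof}
Put $z=1$ and $U=\{(t,y)\in\CC^4\mid\tau\neq0\}$. The open subset is $U/\CC^*$, and $M$ is homogeneous. So by generic smoothness it suffices to prove that $M$, as a function of $(t,y,a)\in U\times(\CC^*)^3$, is transversal to the strata. We may use the $A_j$ as coordinates instead of the $a_j$.

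Let $N$ be a symmetric matrix with $MN=0$ which is orthogonal to the image of the differential. We must show that $N=0$.

Assume first that $y\ne0$. Up to a linear isomorphism, $(t,y)\mapsto e$ is the map $(t,y)\mapsto t\otimes y$. So $e\neq0$, and the image of its differential is the tangent space $e^\perp$ of the cone $\sum e_j^2=0$. Consequently
\[
N=\begin{pmatrix}
\kappa e_0&\beta_1&\beta_2&\beta_3\\ \beta_1&\kappa e_1&-\beta_3&-\beta_2\\
\beta_2&-\beta_3&\kappa e_2&-\beta_1\\ \beta_3&-\beta_2&-\beta_1&\kappa e_3
\end{pmatrix}
\]
for some $\kappa,\beta_j\in\CC$. For each cyclic permutation $(j,k,l)$ we compute
\begin{align*}
0=(MN)_{0j}+(MN)_{j0}&=(e_0+e_j)(\kappa A_j+\beta_j),\\
0=(MN)_{kl}+(MN)_{lk}&=(e_k+e_l)(\kappa A_j-\beta_j).
\end{align*}
Suppose that $\kappa\ne0$. Since $A_j\neq0$, we get $(e_0+e_j)(e_k+e_l)=0$ for $j=1,2,3$. This selects one edge from each of the three pairs of opposite edges of a tetrahedron, and three such edges form a star or a triangle. For a star, $e$ is a permutation of $(\lambda,-\lambda,-\lambda,-\lambda)$. For a triangle, three coordinates of $e$ vanish. In both cases $\sum e_j^2=0$ forces $e=0$, a contradiction. So $\kappa=0$. Then $0=(MN)_{00}+(MN)_{jj}=2A_j\beta_j$, and $N=0$.

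Now let $y=0$. Then $M$ has a basis of eigenvectors with entries $\pm1$. The eigenvalues are $\pm A_1\pm A_2\pm A_3$ with an even number of minus signs. The sum of any two of them is $\pm2A_j\ne0$, so at most one vanishes. Thus $N$ is a multiple of $\xi\xi^t$ for one of these eigenvectors $\xi$. Since $\xi^t(\partial M/\partial A_1)\xi=\pm4$, we get $N=0$.
\end{proof}

On $z=0$ the matrix is $\diag(e_0,\ldots,e_3)$. So $S\cap\{z=0\}$ is the union of the four sections
\[
E_j=\{z=e_j=0\}
\]
of $T\to\PP^1$, which $G$ permutes simply transitively. The determinant of any two of the linear forms $e_j(t,\cdot)$ is a nonzero constant multiple of $s_1$, $s_2$ or $s_3$. Hence each nonspecial fiber of $S$ meets $z=0$ transversally in four points, and $M$ has rank $3$ there.

Moreover, no component of $S$ lies in a fiber or in $z=0$. By Lemma \ref{lemnodes}, for general $a$ the surface $S$ is reduced, and outside the special fibers its only singularities are nodes at the points of rank $2$.

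\subsection{The special fibers}

The special fibers of $S$ are double conics. The equations \eqref{norm} below are the usual local model for a hyperelliptic fiber in a pencil of plane quartics (see \cite{Reid} and \cite{CP}).

\begin{proposition}\label{propspecial}
For general $a$ the surface $S$ is irreducible, and its normalization $\nu\colon S'\to S$ has the following properties.
\begin{enumerate}
\item[(i)] The special fibers of $S'\to\PP^1$ are smooth and irreducible, and $S'$ is smooth along them.
\item[(ii)] $G$ acts freely on $S'$.
\item[(iii)] The $E_j$ lift to disjoint sections of $S'$, and $\divi(z)=E_0+\dots+E_3$.
\item[(iv)] $M^*_{jj}/\tau$ is a regular section on $S'$ without zeros on $E_j$.
\item[(v)] There is a $G$-equivariant isomorphism $\omega_{S'}\cong\nu^*\sO(2,1)$, under which $zs_1,zs_2,zs_3$ form a basis of $H^0(\omega_{S'})$.
\end{enumerate}
\end{proposition}

\begin{proof}
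The matrix $M$, the relations \eqref{rel} and the table \eqref{action} are preserved by cyclic permutation of the indices $1,2,3$. So it suffices to work near a zero of $s_1$. Put
\[
\varepsilon=s_1/s_2,\qquad c=s_3/s_2,\qquad \zeta=zs_2^2 .
\]
Then $\varepsilon$ is a local coordinate on $\PP^1$, we have $c^2=-1-\varepsilon^2$, and $(e_0:e_2:\zeta)$ are coordinates on the fibers of $T$. By \eqref{rel},
\[
e_1=\varepsilon e_2-ce_0,\qquad e_3=\varepsilon e_0+ce_2,\qquad (A_1,A_2,A_3)=(a_1\varepsilon,\ a_2c,\ a_3c\varepsilon)\,\zeta .
\]
Define $Q=e_0e_2-A_2^2$ and $Q'=e_1e_3-A_2^2$. Then
\[
Q'=Q+\varepsilon r,\qquad r=c(e_2^2-e_0^2)+2\varepsilon e_0e_2 .
\]
Formula \eqref{det} becomes $f=QQ'-\varepsilon^2\Phi$, where $\Phi$ is the regular expression given by
\begin{align*}
\varepsilon^2\Phi={}&A_1^2(e_0e_1+e_2e_3)+A_3^2(e_0e_3+e_1e_2)-2A_1A_2A_3(e_0+e_1+e_2+e_3)\\
&+2A_2^2(A_1^2+A_3^2)-(A_1^2-A_3^2)^2 .
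\end{align*}
With a new variable $v$ of weight $2$, the equations
\begin{equation}\label{norm}
Q=\varepsilon v,\qquad v^2+rv=\Phi
\end{equation}
define a scheme which is finite over $S$ and isomorphic to $S$ for $\varepsilon\neq0$. Its fiber over $\varepsilon=0$ is the double cover of the conic $Q=0$ branched along $\Delta=r^2+4\Phi$.

We claim that for general $a$ this conic is smooth, $\Delta$ has eight distinct zeros on it, and none of them lies on the line $e_0=ce_2$. These conditions are open in $a\in\CC^3$, so we may check them for $a=(0,1,1)$. At $\varepsilon=0$ we then have
\[
Q=e_0e_2+\zeta^2,\qquad e_0e_3+e_1e_2=0,\qquad \Phi=2\zeta^4 .
\]
On the conic $(e_0:e_2:\zeta)=(\lambda^2:-1:\lambda)$ this gives
\[
\Delta=8\lambda^4-(1-\lambda^4)^2=-(\lambda^8-10\lambda^4+1),
\]
which has eight distinct roots. On the line $e_0=ce_2$ we have $\lambda^4=-1$ and $\Delta=-12$. This proves the claim.

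(i) By the claim, the fiber of \eqref{norm} over $\varepsilon=0$ is a smooth irreducible curve. So near this fiber the two equations define a smooth surface, smooth over the base, and this surface is $S'$. The nearby fibers are smooth plane quartics. Since $S$ has no component in a fiber, it is irreducible.

(ii) A fixed point of $g_1$ lies over a zero of $s_1$. The element $g_1$ sends $\varepsilon$ to $-\varepsilon$, fixes $\zeta$, and exchanges $Q$ and $Q'$. So it changes the sign of $2v+r=(Q+Q')/\varepsilon$. On the plane $\varepsilon=0$ it acts by
\[
(e_0,e_2,\zeta)\mapsto(ce_2,-ce_0,\zeta).
\]
The eigenspaces are the line $e_0=ce_2$, with eigenvalue $1$, and the point $(-c:1:0)$, which is not on the conic. At the two points of the conic on this line we have $(2v+r)^2=\Delta\ne0$. Hence $g_1$ has no fixed point.

(iii) At $\varepsilon=0$, the sections $E_0,E_1$ pass through $(0:1:0)$ and $E_2,E_3$ pass through $(1:0:0)$. We have $Q=0$ on $E_0$ and $E_2$, and $Q'=0$ on $E_1$ and $E_3$. So $v=0$ on the first two sections and $v=-r$ on the other two. As $r\neq0$ at both points, the four sections are disjoint on $S'$. The divisor of $z$ is reduced because it is reduced on the nonspecial fibers and contains no special fiber.

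(iv) By the symmetry under $G$ we may take $j=0$. We have
\[
M^*_{00}=e_1e_2e_3-e_1A_1^2-e_2A_2^2-e_3A_3^2+2A_1A_2A_3\equiv e_2Q'\pmod{\varepsilon^2}.
\]
So $M_{00}^*/\varepsilon$ is regular on $S'$ and equals $e_2(v+r)$ on the special fiber. Its value at the point of $E_0$ is $e_2r\ne0$. On $E_0\cap\{\tau\neq0\}$ we have $M^*_{00}=e_1e_2e_3\neq0$.

(v) By adjunction $\omega_S=\sO_S(8,1)$. Substituting $Q=\varepsilon v$ gives $f=\varepsilon^2(v^2+rv-\Phi)$. Hence the residue generator of the canonical sheaf of the complete intersection \eqref{norm} is, up to sign, $\varepsilon$ times that of $S$. Thus
\[
\nu^*\sO(2,1)\to\omega_{S'},\qquad p\mapsto\Res\frac{\tau p\,\Omega}{f},
\]
is an isomorphism. Here $\Omega$ is the contraction of $dt_0\wedge dt_1\wedge dy_0\wedge dy_1\wedge dz$ with the two Euler vector fields. The isomorphism is equivariant, since $\tau$, $f$ and $\Omega$ are invariant.

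Locally $\nu_*\sO_{S'}=\sO_S+\sO_Sv$, so $\varepsilon\cdot\nu_*\sO_{S'}=(\varepsilon,Q)\sO_S$. If $p$ is a global section of $\nu^*\sO(2,1)$, then $\tau p$ is therefore a section of $\sO_S(8,1)$ which vanishes on the six conics. As $H^1(T,\omega_T)=0$, it comes from a polynomial of degree $(8,1)$. This polynomial is linear on the fibers of $T$, so it vanishes on the six planes and is divisible by $\tau$. Hence $p$ is a polynomial of degree $(2,1)$, that is, $z$ times a quadratic form in $t$.
\end{proof}

\section{Surfaces with $K^2=4$}

We fix $a\in(\CC^*)^3$ such that Propositions \ref{proptrans} and \ref{propspecial} hold.

\subsection{The covering surface}

On the part of $S$ where $z\tau\ne0$ and $M$ has rank $3$, the equations
\begin{equation}\label{cover}
\tau\,w_jw_k=z\,M^*_{jk},\qquad 0\le j,k\le3,
\end{equation}
define an \'etale double cover inside the total space of $\sO(3,2)^4$. Let $\pi\colon\tilde Y\to S'$ be the normalization of $S'$ in this cover. By \eqref{equiv} the group $G$ acts on $\tilde Y$. The action is free because it is free on $S'$. We write $\sO(m,n)$ also for the pull-back to $\tilde Y$, and $F$ for the class of a fiber of $\tilde Y\to\PP^1$.

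\begin{proposition}\label{propY}
The surface $\tilde Y$ is smooth and irreducible. The reduced preimages $\tilde E_j$ of the $E_j$ are disjoint $(-1)$-curves. Let $Y$ be their contraction and let $L$ be the image of $F$. Then $G$ acts freely on $Y$, the class $K_Y=2L$ is ample, $L^2=4$, and $H^0(K_Y)^G=0$.
\end{proposition}

\begin{proof}
By Proposition \ref{propspecial} (iii) and (iv), the section $zM^*_{jj}/\tau$ vanishes to order one along $E_j$. It does not vanish identically on the special fibers, which are irreducible and meet $E_j$. So the branch divisor of $\pi$ is the smooth curve $E_0+\dots+E_3$. Hence $\tilde Y$ is irreducible, and it is smooth over the smooth points of $S'$. Over the nodes it is smooth by Lemma \ref{lemnodes}.

Put $\tilde E=\sum\tilde E_j$. Then $\divi(z)=2\tilde E$, and Proposition \ref{propspecial} (v) gives
\[
K_{\tilde Y}=\pi^*K_{S'}+\tilde E=2F+3\tilde E .
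\]
The $\tilde E_j$ are disjoint sections, so adjunction reads $-2=2+4\tilde E_j^2$. Thus $\tilde E_j^2=-1$. The pull-back of $L$ is $F+\tilde E$, which gives $K_Y=2L$ and $L^2=4$.

The divisor $\tilde E$ is ample on the fibers, since $\tilde Y\to T$ is finite. So $F+\tilde E$ is positive on every irreducible curve other than the $\tilde E_j$, and $L$ is ample. The group $G$ permutes the $\tilde E_j$ freely, so it acts freely on $Y$.

The pull-back of $\omega_Y$ and $\pi^*\omega_{S'}$ are the same subsheaf $\omega_{\tilde Y}(-\tilde E)$ of $\omega_{\tilde Y}$. We obtain equivariant isomorphisms
\begin{equation}\label{pluri}
H^0(Y,nK_Y)\cong H^0(\tilde Y,\sO(2n,n)).
\end{equation}
Take $n=1$. By Lemma \ref{lemquartic}, a section which is anti-invariant under the involution of $\pi$ vanishes on the general fiber, so it is zero. Hence $H^0(K_Y)=H^0(\omega_{S'})$ has basis $zs_1,zs_2,zs_3$. By \eqref{action}, the group $G$ acts on these sections by its three nontrivial characters.
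\end{proof}

\subsection{The bicanonical system}

\begin{theorem}\label{thm4}
The quotient $X=Y/G$ is a smooth surface with ample canonical class, $p_g=q=0$ and $K_X^2=4$. The base scheme of $|2K_X|$ is one simple point. The bicanonical map is birational onto a surface of degree $15$ in $\PP^4$.
\end{theorem}

\begin{proof}
The invariants follow from Proposition \ref{propY} and \eqref{P2}, and $h^0(2K_X)=5$. By \eqref{pluri} we have $H^0(2K_X)=H^0(\tilde Y,\sO(4,2))^G$. Each $w_j$ is a regular section on $\tilde Y$, because its square is regular by Proposition \ref{propspecial} (iv). The five sections
\begin{gather*}
z^2s_1^2,\qquad z^2s_2^2,\qquad z(e_0+e_1+e_2+e_3),\\
b_0=t_0w_0+t_1w_1+it_1w_2+it_0w_3,\\
b_1=t_1w_0-t_0w_1+it_0w_2-it_1w_3
\end{gather*}
have degree $(4,2)$ and are invariant under $g_2$ and $g_3$.

Let $\xi$ be a local equation of $\tilde E_0$. The first three sections are divisible by $z$, and so by $\xi^2$. By \eqref{cover} and Proposition \ref{propspecial} (iv), $w_0$ is a unit times $\xi$. For $k\neq0$ we have $w_k=w_0M^*_{0k}/M^*_{00}$. Here the polynomial $M^*_{0k}$ is divisible by $z$, since $M$ is diagonal modulo $z$. So $w_k$ vanishes to order at least $3$ along $\tilde E_0$, and
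\begin{equation}\label{lead}
b_0\equiv t_0w_0,\qquad b_1\equiv t_1w_0\pmod{\xi^3}.
\end{equation}
In particular $b_0$ and $b_1$ are linearly independent. They are anti-invariant under the involution of $\pi$, while the first three sections are invariant and independent. Therefore the five sections form a basis of $H^0(2K_X)$.

All of them vanish at the point of $Y$ to which $\tilde E_0$ is contracted. By \eqref{lead}, $b_0$ and $b_1$ have independent linear terms at this point, so it is a simple base point. The first two sections have no common zero outside $\tilde E$. The four curves $\tilde E_j$ form one orbit, so $|2K_X|$ has exactly one base point.

Let $d$ be the degree of the bicanonical map. The product of $d$ and the degree of the image is $(2K_X)^2-1=15$. The first three sections define a rational map $X\dashrightarrow\PP^2$ which factors through the bicanonical map. We compute its degree.

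The function $s_1^2/s_2^2$ has degree $4$ on $\PP^1$. For general $t$ the linear form
\[
\textstyle\sum e_j=(1+i)(t_0-t_1)y_0+(1-i)(t_0+t_1)y_1
\]
is not proportional to $e_0$, and by symmetry it is not proportional to any $e_j$. So $\sum e_j/z$ has degree $4$ on a general fiber of $S$, and degree $8$ on a general fiber of $\tilde Y$. The map therefore has degree $32$ on $Y$ and degree $8$ on $X$. Hence $d$ divides both $8$ and $15$, and $d=1$.
\end{proof}

Together with the results recalled in the Introduction, Theorems \ref{thm3} and \ref{thm4} give the following.

\begin{corollary}
There is a minimal complex surface of general type with $K^2=n$ whose bicanonical system is not base point free if and only if $1\le n\le4$. \qed
\end{corollary}

\subsection{Deformations}

The link between base points and projectively flat bundles which we use next is due to Kotschick \cite{Kot} and to Catanese and Tovena \cite{CT}. We include the argument in the form needed here.

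\begin{theorem}\label{thmdef}
Let $X'$ be a minimal surface which is deformation equivalent to the surface $X$ of Theorem \ref{thm4}. Then $|2K_{X'}|$ has a base point.
\end{theorem}

\begin{proof}
The pull-back of $L$ to $\tilde Y$ is $\sO(1,0)\otimes\sO(\tilde E)$. So $Q_8$ acts on $L$, with $-1$ acting by $-1$. Since $z$ is invariant, $L^2\cong\omega_Y$ equivariantly. Let $V$ be the standard representation of $Q_8\subset SL_2(\CC)$. Then $L\otimes V$ descends to a bundle of rank two on $X$ with determinant $\omega_X$. Its projectivization is flat with holonomy $G\subset PGL_2(\CC)$. Hence the obstruction in $H^2(X,\ZZ/2\ZZ)$ to lifting this flat bundle to $SL_2$ is $K_X$ modulo $2$.

There is a diffeomorphism $X'\to X$ which preserves the canonical class. So $X'$ also carries a flat $\PP^1$-bundle with holonomy $G$ and obstruction $K=K_{X'}$ modulo $2$. By the exact sequence
\[
1\to\{\pm1\}\to GL_2\to PGL_2\times\CC^*\to1
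\]
it is the projectivization of a holomorphic bundle $\sE$ with $\det\sE=\omega_{X'}$. On the associated $G$-cover $\psi\colon Y'\to X'$ we have $\psi^*\sE=L'\oplus L'$ with $2L'=K_{Y'}$. In particular $c_2(\sE)=K^2/4=1$. Riemann--Roch gives $\chi(\sE)=1$, and Serre duality gives $h^2(\sE)=h^0(\sE)$. So $\sE$ has a nonzero section.

Let $D$ be the divisorial part of its zero scheme. Then $L'-\psi^*D$ is effective, so $KD\le2$. Moreover
\[
0\le c_2(\sE(-D))=1-KD+D^2 .
\]
If $D\neq0$, then the Hodge index theorem and $D^2\equiv KD\pmod 2$ give $D^2\le KD-2$ in each of the cases $KD=0,1,2$. This is a contradiction. So the section vanishes at a single reduced point $p$, and we get an extension
\[
0\to\sO_{X'}\to\sE\to\sI_p\otimes\omega_{X'}\to0 .
\]
It does not split, because $\sE$ is locally free. By Serre duality $H^1(\sI_p(2K))\neq0$. As $H^1(2K)=0$, the point $p$ is a base point of $|2K|$.
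\end{proof}

\section*{Summary}

Bicanonical base points occur for every value of $K^2$ which Reider's theorem allows. For $K^2=4$ they occur on a whole connected component of the moduli space, and there can be a single one. Since $2K_X$ is a particular twisted bicanonical class, Theorem \ref{thm4} also settles the twisted versions of these questions \cite[Questions 3 and 4]{FP}.

We have not classified the surfaces with bicanonical base points. We also have not determined the fundamental group of the surfaces with $K^2=4$, beyond its quotient $(\ZZ/2\ZZ)^2$, or whether the base points of the surfaces with $K^2=3$ persist under all deformations.

\end{document}
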